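# The sharp small-energy threshold for symplectic mean curvature flow, and a finite-time singularity in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han and Li proved that a symplectic surface in a Kähler–Einstein surface of positive scalar curvature flows by mean curvature to a holomorphic curve if its Kähler angle energy is much smaller than $r^6$, where $r$ is its regularity scale. We replace $r^6$ by $r^4\log^2(1/r)$, and we assume only that the ambient Kähler metric has positive Ricci curvature. The new threshold is optimal, including the logarithm: we give explicit embedded symplectic spheres in $\mathbb{CP}^2$, with energy $O(r^4\log^2(1/r))$, whose flows become singular in finite time. These spheres also disprove Han and Li's conjecture that symplectic mean curvature flow exists for all time in Kähler–Einstein surfaces of positive scalar curvature.

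## 1. Introduction

Let $(M,J,\omega)$ be a compact Kähler surface, and fix an isometric embedding $M\subset\mathbb R^N$. Let $F:\Sigma\to M$ be an immersion of a closed oriented surface, with area element $dv$, second fundamental form $A$ and mean curvature vector $H$. Its Kähler angle $\alpha$ is defined by $F^*\omega=\cos\alpha\,dv$. The surface is *symplectic* if $\cos\alpha>0$ and *holomorphic* if $\cos\alpha\equiv1$. Put

$$
E(\Sigma)=\int_\Sigma(1-\cos\alpha)\,dv=\operatorname{Area}(\Sigma)-\int_\Sigma\omega,
\qquad
E^*(\Sigma)=\int_\Sigma\frac{\sin^2\alpha}{\cos\alpha}\,dv .
$$

The energy $E^*$ is defined for symplectic surfaces, and then $2E\le E^*$. The Gaussian density ratios are

$$
\Theta(\Sigma;p,s)=\frac1{4\pi s^2}\int_\Sigma e^{-|F-p|^2/4s^2}\,dv .
$$

We use two notions of regularity at scale $r$:

* $(\mathrm C_r)$: $|A|\le 1/r$ everywhere.
* $(\Theta_r)$: $\Theta(\Sigma;p,s)\le1+\varepsilon_0$ for all $p\in\mathbb R^N$ and $0<s\le r$.

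Here $\varepsilon_0$ comes from White's regularity theorem; see (F5) below. Condition $(\Theta_r)$ describes the scale $r_0$ of Han and Li [HL1]. We read their choice of a "sufficiently small" $r_0$ as a bound at all scales $s\le r_0$, which is what is needed to start the flow. They compute the ratios in normal coordinates with a cutoff. For bounded area this changes the bound only by $o(1)$ as $r\to0$.

### Previous results

In a Kähler–Einstein surface, mean curvature flow preserves the symplectic condition, and symplectic flows have no type I singularities [CT, CL, Wa1]. The main theorem of [HL1] says that, when the scalar curvature is positive, a symplectic surface with $(\Theta_r)$ and

$$
E^*(\Sigma)\le c\,r^6/\operatorname{Area}(\Sigma) \tag{1.1}
$$

has a global flow converging to a holomorphic curve. (The dependence on the area appears in their proof.)

Zhang [Z] extended this theorem, with the same threshold, to metrics whose holomorphic sectional curvatures are positive with ratio less than $2$. Such metrics have positive Ricci curvature. The version coupled to Kähler–Ricci flow [HL2] also has the exponent $6$. I know of no better threshold in the literature.

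Other convergence theorems assume a graphical structure [Wa1], pointwise curvature pinching [HL3, Z], or closeness to a fixed minimal surface [Si1, TW]. There is also a small-energy theorem in hyperkähler manifolds [KT].

In the introduction of [HL3], Han and Li conjectured that symplectic mean curvature flow in a Kähler–Einstein surface of positive scalar curvature always exists globally and converges to a holomorphic curve. Finite-time singularities are known in noncompact Ricci-flat spaces, because the almost calibrated Lagrangian examples of Neves [N1] and Lotay–Oliveira [LO] become symplectic after hyperkähler rotation. That construction is unavailable in positive curvature.

### New results

**Theorem A.** *Let $M$ be a compact Kähler surface with positive Ricci curvature, and let $a>0$. There is $\varepsilon=\varepsilon(M,a)>0$ with the following property. Let $0<r\le\frac12$, and let $F_0:\Sigma\to M$ be a closed oriented immersed surface of area at most $a$ satisfying either $(\mathrm C_r)$ or $(\Theta_r)$. If*

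$$
E(\Sigma_0)\le\varepsilon\,r^4\log^2(1/r),
$$

*then the mean curvature flow $F_t$ exists for all $t\ge0$. It converges exponentially fast in $C^\infty$ to a holomorphic immersion $F_\infty$. Under $(\Theta_r)$, every $F_t$ with $0\le t\le\infty$ is an embedding.*

*The same conclusions hold with no area bound if $E(\Sigma_0)\le\varepsilon' r^4$, where $\varepsilon'=\varepsilon'(M)>0$.*

The metric need not be Einstein or pinched, and $\Sigma_0$ is not assumed to be symplectic.

For the second theorem, give $\mathbb{CP}^2=S^5/S^1$ the quotient Fubini–Study metric, which has $\operatorname{Ric}=6g$, and put

$$
\mu=\frac{|Z_1|^2-|Z_2|^2}{|Z_0|^2+|Z_1|^2+|Z_2|^2}.
$$

**Theorem B.** *There are constants $c,C>0$ such that the following holds for all sufficiently small $\delta>0$. Let $k=24\,\delta\log(1/\delta)$ and $r=c\sqrt\delta$. Then*

$$
\Sigma_\delta=\{[Z_0:Z_1:Z_2]:\ 2Z_1Z_2=(\delta-k\mu^2)Z_0^2\}
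$$

*is a smoothly embedded symplectic sphere with these properties.*

1. *Its area is at most $7$, and $\tan\alpha\le k$ everywhere.*
2. *It satisfies both $(\mathrm C_r)$ and $(\Theta_r)$, and $2E(\Sigma_\delta)\le E^*(\Sigma_\delta)\le Cr^4\log^2(1/r)$.*
3. *Its mean curvature flow becomes singular at a time $T<1$.*

Thus $r^4\log^2(1/r)$ cannot be replaced in Theorem A by any function of larger order as $r\to0$, even for embedded symplectic spheres in $\mathbb{CP}^2$. The conjecture of [HL3] fails even when the Kähler angle is arbitrarily small in $C^0$. The symplectic isotopy conjecture is not affected, since decreasing $k$ to $0$ is a symplectic isotopy from $\Sigma_\delta$ to a smooth conic.

### Methods

The proof of Theorem A controls $A$ by integrating the decay of $H$ in time, as in [Li, KT]. The logarithmic gain comes from an elliptic estimate for the Gauss map (Lemma 4.1). That estimate combines a logarithmic cutoff with the truncation method of Boccardo–Gallouët [BG].

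For Theorem B we use symmetry to reduce to a flow of curves, which we force to cross a fixed point of the action. This idea, and the use of enclosed areas, appear in the Lagrangian setting in [N1, N2, LO]. The new ingredient is a weighted signed area that is conserved up to an error quadratic in the Kähler angle.

## 2. Standard facts

In this section $0<r\le1$, and constants depend only on $M\subset\mathbb R^N$. We write $D(x,s)$ for an intrinsic ball in $\Sigma$.

**(F1) Existence and smoothing** (see [Sm]). The flow is unique and continues as long as $|A|$ is bounded. It satisfies $\partial_tg=-2\langle H,A\rangle$, $\partial_t\,dv=-|H|^2dv$, and

$$
\nabla_tA=\nabla^2H+A*A*H+\bar R*H,\qquad
\nabla_tH=\Delta H+A*A*H+\bar R*H, \tag{2.1}
$$

where $\bar R$ is the curvature of $M$.

There is $\tau\in(0,\frac1{100}]$ such that, if $(\mathrm C_r)$ holds initially, the flow exists on $[0,3\tau r^2]$ with $|A|\le2/r$. If $|A|\le3/r$ on $[0,T)$, then $|\nabla^jA|\le C_jr^{-j-1}$ on $[\tau r^2,T)$.

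**(F2) Local geometry.** There is $\kappa\in(0,1)$ such that, if $|A|\le3/r$, the exponential map of $\Sigma$ at each $x$ is a $2$-bi-Lipschitz diffeomorphism from the Euclidean disc of radius $\kappa r$ onto $D(x,\kappa r)$.

**(F3) Area growth** [Si2, §1]. Simon's monotonicity inequality for closed surfaces in $\mathbb R^N$ gives, for all $x$ and $s>0$,

$$
\operatorname{Area}D(x,s)\le Cs^2\Big(\operatorname{Area}(\Sigma)+\int_\Sigma|H|^2\Big).
$$

**(F4) Huisken's monotonicity formula** ([Hu]; see [Wa1] for flows in $M\subset\mathbb R^N$). If $\psi\ge0$ and $(\partial_t-\Delta)\psi\le0$ along the flow, then

$$
t\longmapsto\frac{e^{-Ct}}{4\pi(t_1-t)}\int_\Sigma\psi\,e^{-|F_t-p|^2/4(t_1-t)}\,dv_t
$$

is nonincreasing for $t<t_1$.

**(F5) White's theorem** [Wh], combined with (F4). There are $\varepsilon_0\in(0,\frac14]$, $r_M>0$ and $\Lambda\ge2$ with the following property. If $(\Theta_r)$ holds initially and $r\le r_M$, then the flow exists on $[0,r^2/4]$, and $|A|\le\Lambda/r$ at time $r^2/4$.

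## 3. The self-dual Gauss map

Identify $2$-forms with $2$-vectors. Give $\Lambda^+TM$ half its usual inner product, so that $|\omega|=1$. There is a parallel orthogonal splitting $\Lambda^+TM=\mathbb R\omega\oplus\mathcal K$.

Let $e_1,\dots,e_4$ be an oriented orthonormal frame with $e_1,e_2$ an oriented frame of $\Sigma$, and write $e_{ij}=e_i\wedge e_j$. Define a section $\phi$ of $F^*\mathcal K$ by

$$
\Phi:=e_{12}+e_{34}=\cos\alpha\;\omega+\phi .
$$

Then $|\Phi|=1$ and $|\phi|=\sin\alpha$. Put $Q=|\nabla\Phi|^2$ and $\varrho=\operatorname{Ric}(Je_1,e_2)$.

**Lemma 3.1.** *We have $\frac12|H|^2\le Q\le2|A|^2$. Along mean curvature flow,*

$$
(\partial_t-\Delta)\cos\alpha=Q\cos\alpha+\varrho\sin^2\alpha, \tag{3.1}
$$

$$
(\nabla_t-\Delta)\phi=(Q-\varrho\cos\alpha)\,\phi. \tag{3.2}
$$

Equation (3.1) is known [CL, Wa1], and (3.2) is a version of the Gauss map equation of [Wa2, KT]. We include the computation.

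*Proof.* Complete $\Phi$ to an orthonormal basis of $\Lambda^+$ by $\Phi_2=e_{13}-e_{24}$ and $\Phi_3=e_{14}+e_{23}$. For normal vectors $X_i=X_i^3e_3+X_i^4e_4$, set

$$
\Pi(X_1,X_2):=(1+*)(X_1\wedge e_2+e_1\wedge X_2)=(X_1^4+X_2^3)\Phi_2+(X_2^4-X_1^3)\Phi_3 .
$$

Then $\nabla_j\Phi=\Pi(A_{j1},A_{j2})$, which gives both bounds on $Q$. Also $\nabla_t\Phi=\Pi(\nabla_1H,\nabla_2H)$. Modulo multiples of $\Phi$,

$$
\Delta\Phi\equiv\sum_j\Pi(\nabla_jA_{j1},\nabla_jA_{j2}).
$$

Use the convention $\bar R(X,Y)=[\bar\nabla_X,\bar\nabla_Y]-\bar\nabla_{[X,Y]}$. Put $Y_i=(\bar R(e_1,e_2)e_i)^\perp$ and $\beta(U\wedge V)=\langle\bar R(e_1,e_2)U,V\rangle$. The Codazzi equation gives

$$
(\nabla_t-\Delta)\Phi\equiv\Pi(Y_2,-Y_1)=-\beta(\Phi_2)\Phi_2-\beta(\Phi_3)\Phi_3 .
$$

Since $M$ is Kähler, $\beta$ vanishes on $\mathcal K$ and $\beta(\omega)=-\varrho$. So the right side equals $\varrho(\omega-\cos\alpha\,\Phi)$. The $\Phi$-component of the left side is $Q$, because $|\Phi|=1$. Hence

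$$
(\nabla_t-\Delta)\Phi=Q\Phi+\varrho(\omega-\cos\alpha\,\Phi).
$$

Projecting to $\mathbb R\omega$ and to $\mathcal K$ gives (3.1) and (3.2). ∎

## 4. A gradient estimate with a logarithmic gain

**Lemma 4.1.** *Let $\Sigma$ be a closed Riemannian surface, $x\in\Sigma$, $0<r\le\frac14$, and $L=\log(1/r)$. Suppose that $D=D(x,\kappa r)$ is as in (F2), and that $\operatorname{Area}D(x,s)\le\Gamma s^2$ for all $s>0$. Then every smooth function $u$ on $\Sigma$ satisfies*

$$
\frac1r\int_D|\nabla u|\le C(\Gamma)\left(\frac{\|u\|_\infty}{L}+\int_{D(x,\sqrt r)}|\Delta u|\right).
$$

*Proof.* Write $U=\|u\|_\infty$ and $V=\int_{D(x,\sqrt r)}|\Delta u|$. We may assume $U>0$.

Let $d$ be the distance from $x$. Let $\chi$ equal $1$ for $d\le r$, equal $\frac2L\log(\sqrt r/d)$ for $r\le d\le\sqrt r$, and vanish for $d\ge\sqrt r$. Summing over $O(L)$ dyadic annuli gives $\int|\nabla\chi|^2\le C/L$. Integration by parts gives

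$$
\int\chi^2|\nabla u|^2\le2UV+4U^2\int|\nabla\chi|^2\le 2UV+CU^2/L .
$$

Therefore

$$
\int|\operatorname{div}(\chi^2\nabla u)|
\le V+2\Big(\int\chi^2|\nabla u|^2\Big)^{1/2}\Big(\int|\nabla\chi|^2\Big)^{1/2}
\le C\Big(V+\frac UL\Big)=:K .
$$

Let $u_*$ be a median of $u$ on $D$. For $\ell>0$ put $u_\ell=\max\{-\ell,\min\{\ell,u-u_*\}\}$. Then

$$
\int_D|\nabla u_\ell|^2\le\int\chi^2\langle\nabla u,\nabla u_\ell\rangle=-\int u_\ell\operatorname{div}(\chi^2\nabla u)\le\ell K. \tag{4.1}
$$

Since $0$ is a median of $u_\ell$, the Sobolev–Poincaré inequality on $D$ gives $\int_Du_\ell^4\le Cr^2(\ell K)^2$. Hence

$$
\operatorname{Area}\big(D\cap\{|u-u_*|\ge\ell\}\big)\le Cr^2K^2/\ell^2. \tag{4.2}
$$

Partition $D$ into $D_0=\{|u-u_*|<K\}$ and $D_j=\{2^{j-1}K\le|u-u_*|<2^jK\}$ for $j\ge1$. By (4.1), $\int_{D_j}|\nabla u|^2\le2^jK^2$. By (4.2), and by (F2) when $j=0$, $\operatorname{Area}D_j\le Cr^24^{-j}$. The Cauchy–Schwarz inequality now gives

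$$
\int_D|\nabla u|\le CrK\sum_{j\ge0}2^{-j/2}\le CrK .\qquad∎
$$

## 5. Proof of Theorem A

Both regularity conditions persist when $r$ is decreased. After shrinking $\varepsilon$, we may therefore assume that $r\le\frac14$ and that $r$ is below any given constant depending on $M$.

Write $L=\log(1/r)$ and $E=E(\Sigma_0)$, and take $\varepsilon\le1$. Since $rL^2\le1$, we have $E\le\varepsilon r^3$. Constants depend only on $M$ and $a$, and the dependence on $a$ enters only through Step 4. In Steps 1–6 we assume $(\mathrm C_r)$.

### Step 1. The angle is small and decays

As $\operatorname{Ric}>0$, there are $\gamma_0\in(0,1)$ and $\lambda>0$ such that every oriented plane with $\cos\alpha\ge1-\gamma_0$ has $\sin^2\alpha\le\frac14$ and $\varrho\cos\alpha\ge\lambda$.

Initially $|\nabla\cos\alpha|\le2/r$. If $1-\cos\alpha(x)=\gamma$, then $1-\cos\alpha\ge\gamma/2$ on $D(x,\kappa\gamma r/4)$, so $\gamma^3r^2\le CE$. For small $\varepsilon$ it follows that $\cos\alpha>1-\gamma_0$ on $\Sigma_0$. By (3.1) and the maximum principle, this persists as long as the flow exists.

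Since $\cos^2\alpha+|\phi|^2=1$, we get

$$
Q=|\nabla\phi|^2+|\nabla\cos\alpha|^2\le2|\nabla\phi|^2,\qquad |H|\le2|\nabla\phi|. \tag{5.1}
$$

Equation (3.2) now gives

$$
(\partial_t-\Delta)|\phi|^2\le-|\nabla\phi|^2-2\lambda|\phi|^2 .
$$

Put $P(t)=\int|\phi|^2dv_t$ and $G(t)=\int|\nabla\phi|^2dv_t$. Then $P'\le-G-2\lambda P$ and $P(0)\le2E$, so

$$
e^{2\lambda t}P(t)+\int_0^te^{2\lambda s}G(s)\,ds\le2E. \tag{5.2}
$$

Applying (F4) to $|\phi|^2$ on $[t-\min\{t,1\},t]$ gives

$$
\|\phi(t)\|_\infty^2\le CE\,(1+t^{-1})\,e^{-2\lambda t}. \tag{5.3}
$$

### Step 2. The continuity hypothesis

Put $t_0=\tau r^2$. Let $T$ be the supremum of the times $T'>2t_0$ such that the flow exists on $[0,T']$ and

$$
|A|\le\frac3r\ \text{ on }[0,T'],\qquad\int_{2t_0}^{T'}\|H\|_\infty\,dt\le r. \tag{5.4}
$$

Such times exist by (F1). We work on $[0,T)$, with constants independent of $T$, and will show that $T=\infty$.

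### Step 3. A second-order energy estimate

Differentiate $G$, commute $\nabla_t$ with $\nabla$, and integrate by parts. This gives

$$
G'\le-2\int\langle\nabla_t\phi,\Delta\phi\rangle+C\int|H||\phi||\nabla\phi|+C\int|A||H||\nabla\phi|^2 .
$$

The middle term is at most $CG$ by (5.1). By (3.2),

$$
-2\langle\nabla_t\phi,\Delta\phi\rangle\le-|\Delta\phi|^2+2Q^2|\phi|^2+C|\phi|^2 .
$$

Moreover $Q^2\le Cr^{-2}|\nabla\phi|^2$ by Lemma 3.1, (5.1) and (5.4). Thus

$$
G'+\|\Delta\phi\|_2^2\le b(t)\,G+C(G+P),\qquad
b=C\big(r^{-1}\|H\|_\infty+r^{-2}\|\phi\|_\infty^2\big). \tag{5.5}
$$

On $[0,2t_0]$ we have $b\le Cr^{-2}$. At later times we use (5.3) and (5.4). Together these give

$$
\int_0^Tb\,dt\le C(1+r^{-2}EL)\le C .
$$

Multiply (5.5) by $t\exp(\lambda t-\int_0^tb)$ and integrate. Using (5.2), we obtain

$$
te^{\lambda t}G(t)+\int_0^tse^{\lambda s}\|\Delta\phi\|_2^2\,ds
\le C\int_0^t(1+s)e^{\lambda s}(G+P)\,ds\le CE. \tag{5.6}
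$$

By (5.2), (5.3), (5.6) and the Cauchy–Schwarz inequality,

$$
\int_0^T\big(\|\phi\|_\infty+\|\nabla\phi\|_2\big)\,dt\le C\sqrt E,
\qquad
\int_{t_0}^T\|\Delta\phi\|_2\,dt\le C\sqrt{EL}. \tag{5.7}
$$

### Step 4. The logarithmic gain

Define

$$
m(t)=\sup_{x\in\Sigma}\ \frac1{r^2}\int_{D_t(x,\kappa r)}|H|\,dv_t .
$$

For $t\in[t_0,T)$, (5.6) gives $\int|H|^2\le4G\le CE/r^2\le C$. The area is at most $a$. By (F2) and (F3), Lemma 4.1 applies at every point of $\Sigma_t$, with $\Gamma=\Gamma(M,a)$.

Using a partition of unity, choose finitely many smooth sections $\xi_i$ of $\mathcal K$ over $M$ such that $\sum_i\langle\zeta,\xi_i\rangle^2=|\zeta|^2$ for all $\zeta\in\mathcal K$. The functions $u_i=\langle\phi,\xi_i\circ F_t\rangle$ satisfy

$$
|u_i|\le|\phi|,\qquad
|\nabla\phi|\le\sum_i|\nabla u_i|+C|\phi|,\qquad
|\Delta u_i|\le C\big(|\Delta\phi|+|\nabla\phi|+|\phi|\big).
$$

In the last estimate, the term $|H||\phi|$ has been absorbed using (5.1).

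Apply Lemma 4.1 to each $u_i$, and use $\operatorname{Area}D_t(x,\sqrt r)\le Cr\le C/L$. We find

$$
r\,m(t)\le C\left(\frac{\|\phi\|_\infty}L+\sqrt r\,\big(\|\Delta\phi\|_2+\|\nabla\phi\|_2\big)\right).
$$

Since $\sqrt{rL}\le C/L$, (5.7) yields the main estimate

$$
\int_{t_0}^Tm(t)\,dt\le\frac{C\sqrt E}{rL}\le C\sqrt\varepsilon\;r. \tag{5.8}
$$

For the last assertion of the theorem, replace this step by the Cauchy–Schwarz bound $m\le C(M)\,r^{-1}\|\nabla\phi\|_2$. If $E\le\varepsilon'r^4$, it gives $\int_{t_0}^Tm\le C(M)\sqrt{\varepsilon'}\,r$ with no area bound. The rest of the proof is the same.

### Step 5. Long-time existence

Let $t\in[2t_0,T)$. By (5.4) and $\tau\le\frac1{100}$, the metrics at times in $[t-t_0,t]$ agree up to a factor $2$. After rescaling by $1/r$, (F1) and (F2) give uniformly bounded geometry of all orders on $D_t(x,\kappa r/2)\times[t-t_0,t]$.

On this cylinder, regard the equation for $H$ in (2.1) as a linear parabolic system. Its rescaled coefficients are uniformly bounded in every $C^j$. The local $L^1$–$L^\infty$ estimate for the subsolution $|H|$, followed by interior Schauder estimates, gives

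$$
r^j\|\nabla^jH(t)\|_\infty\le\frac{C_j}{r^2}\int_{t-t_0}^tm(s)\,ds,\qquad j\ge0. \tag{5.9}
$$

Integrating in $t$ and using (5.8), we get

$$
\int_{2t_0}^Tr^j\|\nabla^jH\|_\infty\,dt\le C_j\sqrt\varepsilon\;r. \tag{5.10}
$$

By (2.1), $|\nabla_tA|\le|\nabla^2H|+Cr^{-2}|H|$. Since $|A|\le2/r$ up to time $2t_0$, we conclude that

$$
|A|\le\frac{2+C\sqrt\varepsilon}r\ \text{ on }[0,T),\qquad
\int_{2t_0}^T\|H\|_\infty\,dt\le C\sqrt\varepsilon\;r .
$$

Choose $\varepsilon$ so that $C\sqrt\varepsilon\le\frac12$. If $T$ were finite, the flow and both inequalities in (5.4) would extend past $T$. Hence $T=\infty$.

### Step 6. Convergence

We have $m\le Cr^{-1}\sqrt G$, and $G$ decays exponentially by (5.6). By (5.9), every $\|\nabla^jH\|_\infty$ decays exponentially. All derivatives of $A$ stay bounded.

Integrating $\partial_tg=-2\langle H,A\rangle$ and $\partial_tF=H$ shows that $g_t$ converges to a metric and $F_t$ converges to an immersion $F_\infty$, exponentially fast in $C^\infty$. By Step 1, $\cos\alpha\equiv1$ on the limit, so it is holomorphic.

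### Step 7. The density condition and embeddedness

Now assume $(\Theta_r)$. By (F5), condition $(\mathrm C_{r/\Lambda})$ holds at time $r^2/4$. The quantity $E(\Sigma_t)$ is nonincreasing, because area is nonincreasing and $\int\omega$ is constant. After dividing $\varepsilon$ by $\Lambda^4$, we can apply Steps 1–6 starting from time $r^2/4$. This proves existence and convergence.

To prove embeddedness, put $t_*=r^2/2$, $s=r/2$ and $\eta=\frac14$. By (5.10), for small $\varepsilon$ we have $|F_t-F_{t_*}|\le\eta s$ whenever $t_*\le t\le\infty$. Hence

$$
|F_t-p|^2\ge\frac{|F_{t_*}-p|^2}{1+\eta}-\eta s^2 .
$$

Also $dv_t\le dv_{t_*}$, and $(1+\eta)s^2+t_*\le r^2$. By (F4) and $(\Theta_r)$, for $t_*\le t\le\infty$,

$$
\Theta(\Sigma_t;p,s)\le(1+\eta)e^{\eta/4}\,\Theta\big(\Sigma_{t_*};p,s\sqrt{1+\eta}\big)
\le(1+\eta)e^{\eta/4}e^{Cr^2}(1+\varepsilon_0)\le1.7\,e^{Cr^2}. \tag{5.11}
$$

Suppose $p$ is a double point of $F_t$. Then the Gaussian density there is at least $2$. For $t=0$ this contradicts $(\Theta_r)$. For $t>0$, (F4) gives:

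* $2\le e^{Cr^2}\Theta(\Sigma_0;p,\sqrt t)$ if $0<t\le r^2$;
* $2\le e^{Cr^2}\Theta(\Sigma_{t-s^2};p,s)$ if $r^2<t<\infty$;
* $2\le e^{Cr^2}\Theta(\Sigma_\infty;p,s)$ if $t=\infty$, since $F_\infty$ is a static solution.

For small $r$, the first inequality contradicts $(\Theta_r)$ and the other two contradict (5.11). This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

### 6.1. Invariant surfaces

The circle acts on $\mathbb{CP}^2$ by $[Z_0:e^{i\varphi}Z_1:e^{-i\varphi}Z_2]$. Its generator $X$ satisfies $\nabla\mu=\pm2JX$. Its fixed points are $o=[1:0:0]$, $p_+=[0:1:0]$ and $p_-=[0:0:1]$.

Normalize $|Z|=1$. Where $Z_0\ne0$, put

$$
\sigma=|Z_0|^2,\qquad q=1-\sigma,\qquad f=\frac{2Z_1Z_2}{Z_0^2}.
$$

We only consider points where $f$ is real. There

$$
q^2=\mu^2+f^2\sigma^2. \tag{6.1}
$$

For each $(\mu,f)\in(-1,1)\times\mathbb R$, equation (6.1) has exactly one root $q\in[0,1)$. So $(\mu,f)$ determines a single orbit, and this orbit contains a real point. The orbit is free unless $(\mu,f)=(0,0)$, in which case it is $\{o\}$.

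Away from $(0,0)$, define smooth functions of $(\mu,f)$ by

$$
B=q+f^2\sigma,\qquad w=\frac{\sigma^2}B,\qquad h=\sigma^{3/2}.
$$

From (6.1) we have $q-\mu^2=\sigma B$, $B\,dq=\mu\,d\mu+f\sigma^2df$, and $B\ge q\ge\max\{|\mu|,|f|\sigma\}$. Consequently

$$
|h_\mu|\le\tfrac32,\qquad|h_f|\le\tfrac32h,\qquad h\le(1-|\mu|)^{3/2}, \tag{6.2}
$$

$$
w(\mu,f)\le w(\mu,0)=\frac{(1-|\mu|)^2}{|\mu|},\qquad w(\mu,f)\le\frac1{\sqrt{\mu^2+f^2}}. \tag{6.3}
$$

Equation (6.1) also gives

$$
1-\mu^2=\sigma(1+q+f^2\sigma). \tag{6.4}
$$

Represent real points by $(s,x,y)\in S^2$, so that $\mu=x^2-y^2$ and $f=2xy/s^2$. On $S^2$ one computes

$$
|\nabla\mu|^2=4(q-\mu^2)=4\sigma B,\qquad
|\nabla f|^2=\frac{4q}{\sigma^2}+\frac{4f^2}\sigma=\frac4w,\qquad
\langle\nabla\mu,\nabla f\rangle=0 .
$$

So the metric of $\mathbb{RP}^2$ is $\frac{d\mu^2}{4\sigma B}+\frac w4df^2$. The field $X$ is orthogonal to $\mathbb{RP}^2$ and has length $\sqrt{\sigma B}$.

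Let $u:(-1,1)\to\mathbb R$ be smooth with $u(0)\neq0$, and consider the invariant cylinder $\{f=u(\mu)\}$. A prime will denote the total $\mu$-derivative along the graph of $u$. Define $\theta\in(-\frac\pi2,\frac\pi2)$ by $\tan\theta=hu'$. This is the signed angle between the graph and $\nabla\mu$. With the appropriate orientation, the cylinder has

$$
dv=\tfrac12\sqrt{1+h^2u'^2}\;d\mu\,d\varphi,\qquad\cos\alpha=\cos\theta. \tag{6.5}
$$

**Lemma 6.1.** *If such cylinders move by mean curvature, then*

$$
\frac w4\,u_t=(h\theta)'+h_\mu(\tan\theta-\theta)-\frac{h_f}h\,\theta\tan\theta. \tag{6.6}
$$

*Proof.* The cylinder is invariant under the circle and under complex conjugation. So $H$ is circle-invariant and is tangent to $\mathbb{RP}^2$ at real points. It is therefore determined by the first variation of area among these cylinders.

For a compactly supported variation $\psi$ of $u$, (6.5) gives the first variation

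$$
\pi\int\sin\theta\,(h\psi'+h_fu'\psi)\,d\mu=-\pi\int\psi\,\big(h\theta'\cos\theta+h_\mu\sin\theta\big)\,d\mu .
$$

The normal component of this variation is $\frac12\sqrt w\,\psi\cos\theta$. Its $L^2(dv)$ pairing with the normal velocity is therefore $\pi\int\frac w4u_t\,\psi\cos\theta\,d\mu$. Under mean curvature flow this pairing equals minus the first variation, so

$$
\frac w4u_t=h\theta'+h_\mu\tan\theta .
$$

Substituting $h'=h_\mu+(h_f/h)\tan\theta$ into $(h\theta)'=h\theta'+h'\theta$ gives (6.6). ∎

### 6.2. The initial surface

The set $\Sigma_\delta$ is the zero set of the smooth section $S_\delta=2Z_1Z_2-(\delta-k\mu^2)Z_0^2$ of $\mathcal O(2)$. As $\delta\to0$, this section converges smoothly to $2Z_1Z_2$, which is transverse to zero away from $o$.

In the affine coordinates $\zeta=(Z_1/Z_0,Z_2/Z_0)$,

$$
S_\delta=2\zeta_1\zeta_2-\delta+k\mu^2,\qquad\mu^2\le|\zeta|^4,\qquad|d(\mu^2)|\le C|\zeta|^3 .
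$$

For $|\zeta|\le1$ and small $\delta$, both singular values of $dS_\delta:\mathbb R^4\to\mathbb R^2$ are at least $2|\zeta|-Ck|\zeta|^3\ge|\zeta|$. On the zero set in this ball, $\delta\le2|\zeta|^2$. Hence the singular values of $dS_\delta$ are at least $c_1\sqrt\delta$ along all of $\Sigma_\delta$, while $S_\delta$ is bounded in $C^2$.

By the implicit function theorem, $\Sigma_\delta$ is a smooth embedded surface. In the ball of radius $c_2\sqrt\delta$ in $\mathbb R^N$ about any of its points, it is a single graph over its tangent plane, with second derivatives at most $C/\sqrt\delta$. This gives $(\mathrm C_{c\sqrt\delta})$ for small $c$.

It also gives $(\Theta_{c\sqrt\delta})$ for small $c$. To see this, take any sequence of parameters $\delta$, centres $p$ and scales $s$ with $s/\sqrt\delta\to0$. A subsequence of the surfaces $s^{-1}(\Sigma_\delta-p)$ converges locally in $C^1$ to a plane of multiplicity one or to the empty set. The rescaled area in each unit ball is bounded, so the area in $B_R$ is at most $CR^N$ for $R\ge1$. The Gaussian tails are thus uniformly small, and $\limsup\Theta(\Sigma_\delta;p,s)\le1$.

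The surface $\Sigma_\delta$ consists of $p_\pm$ and the cylinder of

$$
u_0(\mu)=\delta-k\mu^2 ,
$$

so it is a sphere. By (6.2), $|hu_0'|\le2k|\mu|(1-|\mu|)^{3/2}\le k$. By (6.5), and by continuity at $p_\pm$, the sphere is symplectic with $\tan\alpha\le k$.

Formula (6.5) also gives $\int_{\Sigma_\delta}\omega=2\pi$. So the area is at most $2\pi\sqrt{1+k^2}\le7$, and

$$
E^*(\Sigma_\delta)=\int_{\Sigma_\delta}\tan^2\alpha\;\omega\le2\pi k^2\le Cr^4\log^2(1/r),\qquad r=c\sqrt\delta .
$$

This proves assertions 1 and 2.

### 6.3. The shape of the evolving surface

Let $F_t:\Sigma_\delta\to\mathbb{CP}^2$, $0\le t<T\le\infty$, be the maximal smooth flow. Here $\varrho=6\cos\alpha$. Compare (3.1) with the ODE $y'=6y(1-y^2)$. The maximum principle shows that $F_t$ is symplectic and

$$
\tan\alpha\le\nu(t):=ke^{-6t}. \tag{6.7}
$$

By uniqueness, $F_t$ commutes with the circle action and with conjugation. So it sends real points to real points, and it fixes the isolated fixed points $p_\pm$.

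Since $F_t^*\omega$ is nondegenerate and $d\mu=\pm2\iota_X\omega$, the function $\mu\circ F_t$ has no critical points other than $p_\pm$. It therefore parametrizes the other orbits of $\Sigma_\delta$ diffeomorphically by $(-1,1)$.

No point is mapped to $o$. Indeed, such a point would differ from $p_\pm$, so the generator of the action on $\Sigma_\delta$ would be nonzero there. The differential $dF_t$ would send it to $X(o)=0$, which is impossible for an immersion.

Let $z(t)\in\mathbb R\cup\{\infty\}$ be the value of $f\circ F_t$ on the orbit where $\mu\circ F_t=0$. Then $z$ is continuous, and

$$
z(0)=\delta,\qquad z(t)\ne0\quad\text{for all }t<T. \tag{6.8}
$$

Let $T_1\le T$ be maximal such that $0<z<\frac12$ on $[0,T_1)$. Assume $k\le\frac1{20}$.

**Lemma 6.2.** *For $t<T_1$, the surface $F_t(\Sigma_\delta\setminus\{p_\pm\})$ is the cylinder of a smooth function $u(\cdot,t)$ on $(-1,1)$, and*

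$$
|u(\mu,t)-z(t)|\le\frac{6\nu(t)\,|\mu|}{\sqrt{1-\mu^2}}. \tag{6.9}
$$

*Proof.* Fix $t$. Consider the maximal open interval of $\mu$-values about $0$ on which $\sigma>0$ and $f^2\sigma<1$. On it the surface is a graph $f=u(\mu)$, and (6.4) gives

$$
\tfrac13(1-\mu^2)\le\sigma\le1-\mu^2 .
$$

By (6.7), $|u'|\le\nu\sigma^{-3/2}\le6\nu(1-\mu^2)^{-3/2}$. Integration gives (6.9) on this interval. Hence $|u|\sqrt\sigma\le\frac12+6\nu\le\frac45$.

This bound and the lower bound on $\sigma$ show that the interval has no endpoint inside $(-1,1)$. ∎

### 6.4. An almost conserved quantity

Define the weighted signed area

$$
I[u]=\int_{-1}^1\int_0^{u(\mu)}w(\mu,f)\,df\,d\mu ,
$$

and write $I(t)=I[u(\cdot,t)]$ for $t<T_1$. The integral converges absolutely by (6.3) and (6.9).

**The quantity $I$ changes by $O(k^2)$.** Let $I_\gamma(t)$ be the same integral restricted to $|\mu|\le1-\gamma$. The weight $w$ is smooth near the graph of $u$, so $\frac d{dt}I_\gamma=\int_{-1+\gamma}^{1-\gamma}wu_t\,d\mu$.

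Use (6.6), together with (6.2), $|\theta|\le|\tan\theta|\le\nu$, and $|\tan\theta-\theta|\le\nu^3/3$. We obtain

$$
\Big|\frac{dI_\gamma}{dt}\Big|\le8\gamma^{3/2}\nu+12\Big(\frac{\nu^3}3+\nu^2\Big)\le8\gamma^{3/2}\nu+16\nu^2 .
$$

Integrating in time and letting $\gamma\to0$ gives

$$
|I(t)-I(0)|\le\tfrac43k^2. \tag{6.10}
$$

**Its initial value is negative.** By (6.3) and dominated convergence,

$$
\lim_{k\to0}\frac{I[-k\mu^2]}k=-\int_{-1}^1|\mu|(1-|\mu|)^2\,d\mu=-\frac16 .
$$

The graphs of $-k\mu^2$ and $u_0$ bound a strip of vertical width $\delta$. Among $f$-intervals of length $\delta$, the integral of $(\mu^2+f^2)^{-1/2}$ is largest on the one centred at $0$. So the strip contributes at most

$$
\int_{-1}^12\operatorname{arsinh}\frac\delta{2|\mu|}\,d\mu\le2\delta\log\frac1\delta+C\delta=\frac k{12}+o(k).
$$

Thus $I(0)\le-k/12+o(k)$. By (6.10), for all small $\delta$,

$$
I(t)\le-\frac k{13}\qquad\text{for }0\le t<T_1. \tag{6.11}
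$$

**A lower bound.** Since $z(t)>0$, (6.9) bounds the negative part of $u$ by $6\nu|\mu|/\sqrt{1-\mu^2}$. By (6.3), the region where $u<0$ contributes to $I(t)$ at least

$$
-6\nu\int_{-1}^1\frac{(1-|\mu|)^2}{\sqrt{1-\mu^2}}\,d\mu\ \ge\ -12\nu\int_0^1(1-\mu)^{3/2}\,d\mu\ \ge\ -5\nu .
$$

Hence

$$
I(t)\ge-5ke^{-6t}\qquad\text{for }0\le t<T_1. \tag{6.12}
$$

**We have $T_1=T$.** Suppose $z(t)\ge\frac14$ for some $t<T_1$. For small $k$, (6.9) gives $u\ge\frac18$ on $|\mu|\le\frac12$. The region where $u>0$ then contributes at least an absolute constant $c_3>0$ to $I(t)$. So $I(t)\ge c_3-5k>0$, contradicting (6.11).

Therefore $0<z<\frac14$ on $[0,T_1)$. If $T_1<T$, maximality of $T_1$ would force $z(T_1)=0$, contradicting (6.8). So $T_1=T$.

Finally, (6.11) and (6.12) give $e^{6t}\le65$ for every $t<T$. Hence

$$
T\le\tfrac16\log65<1 .
$$

By (F1), $|A|$ is unbounded as $t\uparrow T$. This proves assertion 3 and completes the proof of Theorem B. ∎
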